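\documentclass[11pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\textup{d}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{assumption*}{Assumptions on the potential and the data}
\numberwithin{lemma}{section}
\numberwithin{proposition}{section}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[From the truncated BBGKY hierarchy to the Landau equation]{On the Landau limit of the truncated BBGKY hierarchy for large data and all times}
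\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the spatially homogeneous BBGKY hierarchy, truncated at pair correlations, is globally solvable in the weak-coupling regime. Its solution converges to that of the Landau--Coulomb equation uniformly on $[0,\infty)$ and at the optimal rate. The initial distribution may be far from equilibrium, and the potential belongs to a class with Fourier decay of order $|p|^{-3}$. We treat the hierarchy as a wave equation with memory and derive high-order energy estimates that are uniform in time and in the length of the memory.
\end{abstract}

\maketitle

\section{Introduction}
This work concerns a kinetic equation with memory that lies between Newton's laws and the Landau equation of plasma physics. In a weakly coupled gas, a collision lasts for a short time $\eps>0$, and the correlations it creates act on the velocity distribution $f=f(t,v)$ at later times. If correlations among three or more particles are discarded, then
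\begin{equation}\label{main}
\partial_t f=\nabla\cdot\int_{\R^3}\frac1\eps\int_0^t K\Big(\frac{t-s}{\eps},v-v_*\Big)\big(f_*\nabla f-f\,(\nabla f)_*\big)(s)\dd s\dd v_*,\qquad f(0)=f_0 .
\end{equation}
Here $f_*=f(s,v_*)$, and the matrix $K$ is determined by the interaction potential; see Section~\ref{Sec:Model}. The Landau equation results from making the memory instantaneous. This Markovian limit is singular, since it turns a hyperbolic equation into a parabolic one. To our knowledge, it has been justified only for short times, for data close to a Maxwellian, and for one particular potential~\cite{VW,Winter}. We justify it for large data, for all times, and for a class of potentials containing that one. We also find the exact order of the error and the final state of \eqref{main}; see Theorem~\ref{Thm:Main}.

Our time-uniform energy estimates have a precedent in nonlinear acoustics. Nikoli\'c and Said-Houari~\cite{NS}, building on~\cite{RS}, obtain global solutions of the Jordan--Moore--Gibson--Thompson equation with memory from a sequence of energy estimates for the space-differentiated problem. Auxiliary identities supply the part of the dissipation that the basic energy misses. The quadratic gradient nonlinearity is then controlled by the completed dissipation and a lower-order norm that is bounded in time. We prove estimates of a similar kind for \eqref{main}, where the memory is the only source of dissipation, degenerates for large velocities, and depends on the unknown.

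Section~\ref{Sec:Model} presents the model, earlier results, and our assumptions. Section~\ref{Sec:Aux} gathers properties of the kernel and of the Landau flow. In Section~\ref{Sec:Setting}, we introduce the dissipation norms and the linearization. The energy estimates are proved in Section~\ref{Sec:Energy} and used in Section~\ref{Sec:Linear} to solve the linearized problem. Section~\ref{Sec:Global} contains the main theorem.

\section{Modeling and previous work}\label{Sec:Model}
Consider a spatially homogeneous gas of density $\eps^{-3}$ with pair potential $\sqrt\eps\,\phi(x/\eps)$. Let $\sqrt\eps\,\eta(t,x,v,v_*)$ be the pair correlation at distance $\eps x$, and put
\[
w=v-v_*,\qquad r=|w|,\qquad \Pi=I-\frac{w\otimes w}{r^2},\qquad Z(f)=f_*\nabla f-f\,(\nabla f)_* .
\]
For initially independent particles, the formally leading terms of the BBGKY hierarchy form the system
\begin{equation}\label{BBGKY}
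\begin{cases}
\displaystyle\partial_t f=\nabla\cdot\iint\nabla\phi(x)\,\eta\dd x\dd v_*,\\[2mm]
\eps\,\partial_t\eta+w\cdot\nabla_x\eta=\nabla\phi(x)\cdot Z(f),\qquad \eta(0)=0;
\end{cases}
\end{equation}
see~\cite{BPS,VW}. The correlation solves a transport equation and records the past of $f$, much like the history variable of Dafermos~\cite{Dafermos} used in~\cite{NS}. Eliminating it gives \eqref{main} with
\begin{equation}\label{Kdef}
K(\tau,w)=-\nabla^2(\phi*\phi)(\tau w)=(2\pi)^{-3}\int|\mathcal F\phi(p)|^2\,p\otimes p\;e^{i\tau p\cdot w}\dd p .
\end{equation}
For a radial potential, $K(0,w)=\kappa(0)I$ is a constant multiple of the identity. If $f$ has unit mass, differentiating \eqref{main} therefore yields
\[
\eps\,\partial_t^2f-\kappa(0)\Delta f=\nabla\cdot\int\frac1\eps\int_0^t\partial_\tau K\Big(\frac{t-s}\eps,w\Big)Z(f)(s)\dd s\dd v_* .
\]
This is a wave equation with memory and a quadratic gradient nonlinearity. After a normalization of time, the formal limit of \eqref{main} is the Landau--Coulomb equation
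\begin{equation}\label{Landau}
\partial_t\bar f=\nabla\cdot\int a(w)Z(\bar f)\dd v_*,\qquad a(w)=\frac{\Pi}{r},\qquad \bar f(0)=f_0 .
\end{equation}

The limit equation is now well understood. Its theory near Maxwellians was developed in~\cite{DL,Guo}, and in~\cite{CM} for polynomial weights. Convergence to equilibrium for large data is proved in~\cite{CDH}, and Guillen and Silvestre~\cite{GS} have shown that smooth solutions do not blow up.

Much less is known about its derivation. Bobylev, Pulvirenti and Saffirio~\cite{BPS} proved that the particle system and the Landau equation are consistent to first order in time. Vel\'azquez and Winter~\cite{VW} were the first to pass to the limit in \eqref{main} on a time interval independent of $\eps$. They take $\mathcal F\phi$ proportional to $(1+|p|^2)^{-3/2}$, cut off small relative velocities, and require that the interval be short and the data close to a Maxwellian. Winter~\cite{Winter} removed the cut-off. These two papers are the closest to ours. The Laplace transform in time, a dissipation norm depending on frequency and direction, and a fixed-point formulation for perturbations of zero mass go back to~\cite{VW}, and we use all three. What we add are estimates that need no exponential weight in time, and a linear theory along an arbitrary Landau trajectory.

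\begin{assumption*}
The potential $\phi\in H^1(\R^3)$ is real and radial, and the following conditions hold.
\begin{enumerate}
\item[(P1)] $\nabla(\phi*\phi)(x)=-\kappa(|x|)\,x$, where $\kappa$ is smooth on $[0,\infty)$ and decays rapidly together with all its derivatives.
\item[(P2)] $|\mathcal F\phi(p)|\ge c\,(1+|p|^2)^{-3/2}$ for some $c>0$.
\item[(P3)] $\int_0^\infty\kappa=1$.
\item[(D)] $f_0$ is a Schwartz function with $0\le f_0\le Ce^{-c|v|^2}$ for some $c,C>0$, and $\int f_0\,(1,v,|v|^2)\dd v=(1,0,3)$.
\end{enumerate}
\end{assumption*}

Condition (P3) and the values of the moments are normalizations, achieved by a translation in $v$ and a scaling of $f$, $v$, $t$ and $\eps$. The potential $\phi_0$ of~\cite{VW,Winter} corresponds to
\begin{equation}\label{phi0}
\mathcal F\phi_0=\sqrt{32\pi}\,(1+|p|^2)^{-3/2},\qquad \phi_0*\phi_0=(1+|x|)e^{-|x|},\qquad \kappa(x)=e^{-x}.
\end{equation}
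Conditions (P1) and (P2) also hold for the sum of any positive multiple of $\phi_0$ and any radial Schwartz function with non-negative Fourier transform. Condition (P2) ensures that the memory damps high frequencies, and it excludes smooth potentials. We make no claim about those, nor about the error made in truncating the hierarchy.

\section{Auxiliary results}\label{Sec:Aux}
By (P1), the kernel and its divergence $B=\operatorname{div}_wK$ are
\begin{equation}\label{KB}
K=\partial_\tau\big(\tau\kappa(\tau r)\big)I-\tau r\kappa'(\tau r)\,\Pi,\qquad B=\tau\big(4\kappa'(\tau r)+\tau r\kappa''(\tau r)\big)\frac wr .
\end{equation}
In particular, $\int_0^\infty K\dd\tau=a$. After an integration by parts in $v_*$, equation \eqref{main} reads $\partial_tf=\cQ(f,f)$, where
\[
\cQ(h,F)=\nabla\cdot\int\frac1\eps\int_0^t\Big[K\Big(\frac{t-s}\eps,w\Big)(h_*\nabla F)(s)-B\Big(\frac{t-s}\eps,w\Big)(h_*F)(s)\Big]\dd s\dd v_* .
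\]
A hat denotes the Laplace transform. Its variable is $z$ for the kernels and $\zeta=\sigma+i\omega$ for functions of $t$, and the two are always related by $z=\eps\zeta$. For functions of $v$ alone, we set
\[
Q_z(h,F)=\nabla\cdot\int\big(\hat K(z,w)\nabla F-\hat B(z,w)F\big)h_*\dd v_*,\qquad \re z\ge0 .
\]
Thus $Q_0$ is the Landau operator. If $h$ is independent of time, the transform of $\cQ(h,F)$ is $Q_z(h,\hat F)$. Taking $w$ as the variable of integration, we see that $\cQ$ and $Q_z$ obey the Leibniz rule
\begin{equation}\label{Leibniz}
\partial^\alpha\cQ(h,F)=\sum_{\beta\le\alpha}\binom\alpha\beta\cQ(\partial^\beta h,\partial^{\alpha-\beta}F).
\end{equation}

\subsection{Notation}
We write $\rho=(1+|v|^2)^{1/2}$, $\|F\|_{H^n_l}^2=\sum_{|\alpha|\le n}\|\rho^l\partial^\alpha F\|_{L^2}^2$ and $L^2_l=H^0_l$. Norms in time are taken over $(0,\infty)$. A function is \emph{mass-free} if its integral in $v$ vanishes at all times. We denote by $M_\Theta$ the centered Maxwellian of unit mass and temperature $\Theta$, and set $M=M_1$. By $PF$ we mean the element of $\operatorname{span}\{M,v_iM,|v|^2M\}$ with the same mass, momentum and energy as $F$. Constants, including those implied by $\lesssim$, may depend on $\phi$, $f_0$ and the indices of the spaces. They never depend on $\eps\in(0,1]$, $t$ or $\zeta$.

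For $\re z\ge0$, let
\[
\Lambda=\rho+|z|,\qquad \nu=1+|z|,\qquad \theta=\min\{1,|z|+\rho^{-1}\},
\]
so that $\max\{\rho,\nu\}\le\Lambda\le\rho\nu$ and $\max\{|z|/\nu,\nu/\Lambda\}\le\theta$. For $\xi\in\C^3$, let $\xi^\perp$ be its component orthogonal to $e=v/|v|$, and define
\[
|\xi|_z^2=\frac{\rho}{\Lambda^2}|\xi^\perp|^2+\frac{\rho\nu^2}{\Lambda^4}|\xi|^2 .
\]
It follows from this definition that
\begin{equation}\label{elem}
\begin{gathered}
|\xi|_z\lesssim\rho^{-1/2}|\xi|,\qquad \frac{\nu}{\Lambda^2}|\xi|\le\rho^{-1/2}|\xi|_z,\\
|v|_z\le\theta\rho^{1/2},\qquad \frac{\rho^{1/2}}{\Lambda}\Big(|\xi^\perp|+\frac{|\xi|}\rho\Big)\lesssim|\xi|_z .
\end{gathered}
\end{equation}
By the last inequality, translating $v$ by at most one changes $|\cdot|_z$ by a bounded factor. We also use the weight $\Gamma=\rho_*^5(1+r^{-2})$. Splitting at $r=1$ gives
\begin{equation}\label{Gamma}
\Big\|\int\Gamma|h_*|\dd v_*\Big\|_{L^\infty}\lesssim\|\rho^9h\|_{L^\infty},\qquad
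\Big\|\int\Gamma|h_*|\dd v_*\Big\|_{L^2+L^\infty}\lesssim\|h\|_{L^2_7}.
\end{equation}

\subsection{Inequalities for the kernel}
The matrix $\hat K$ is not controlled by its real part. The next lemma shows that the excess can be chosen independent of $v_*$. It therefore disappears upon integration against a mass-free function.

\begin{lemma}\label{Lem:Upper}
Let $b_0=-2v/(\rho\Lambda^2)$. There is a scalar $m_0=m_0(z,v)$ with $|m_0|\lesssim|z|/\Lambda^2$ such that, for $\re z\ge0$ and $\xi,\xi'\in\C^3$,
\begin{equation}\label{upper}
|\xi\cdot(\hat K-m_0I)\xi'|\lesssim\Gamma|\xi|_z|\xi'|_z,\qquad |\hat B-b_0|\lesssim\Gamma\frac{\nu}{\rho\Lambda^2}.
\end{equation}
Consequently, for every $u\in\C$,
\begin{align}
\big|\xi\cdot\big((\hat K-m_0I)\xi'-(\hat B-b_0)u\big)\big|&\lesssim\Gamma\big(|\xi'|_z+\rho^{-3/2}|u|\big)|\xi|_z,\label{F1}\\
\big|\xi\cdot(\hat K\xi'-\hat Bu)\big|&\lesssim\Gamma\rho^{-1/2}\big(|\xi'|+|u|\big)|\xi|_z.\label{F2}
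\end{align}
\end{lemma}

\begin{proof}
Put $d=r+|z|$. If $\psi$ is smooth and rapidly decaying on $[0,\infty)$, then scaling and $j+1$ integrations by parts give $|\int_0^\infty\tau^j\psi(\tau r)e^{-z\tau}\dd\tau|\lesssim d^{-j-1}$. By \eqref{KB}, we thus have $\hat K=m_1I+m_2\Pi$ and $\hat B=m_3w/r$, where $m_j=m_j(z,r)$ and
\begin{gather*}
|m_1|\lesssim|z|d^{-2},\qquad|\partial_rm_1|\lesssim|z|d^{-3},\qquad|m_2|\lesssim rd^{-2},\\
|m_3|\lesssim d^{-2},\qquad|\partial_rm_3|+|\partial_zm_3|\lesssim d^{-3},\qquad m_3(0,r)=-2r^{-2}.
\end{gather*}
Set $m_0=m_1(z,\rho)$. Since $|w-\rho e|\le2\rho_*$,
\begin{equation}\label{geom}
|r-\rho|\le2\rho_*,\qquad\Big|\frac wr-e\Big|\lesssim\frac{\rho_*}\rho,\qquad|\Pi\xi-\xi^\perp|\lesssim\frac{\rho_*}{\rho}|\xi|,\qquad\frac1{d^2}\lesssim\frac{\rho_*^2(1+r^{-2})}{\Lambda^2}.
\end{equation}
Together with \eqref{elem}, this yields $|m_2||\Pi\xi||\Pi\xi'|\lesssim\Gamma|\xi|_z|\xi'|_z$. Moreover,
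\[
\Big|\int_r^\rho\frac{\dd x}{(x+|z|)^3}\Big|=\frac{|r-\rho|(d+\Lambda)}{2d^2\Lambda^2}\lesssim\frac{\Gamma}{\Lambda^3}.
\]
Hence $|m_1-m_0|\lesssim\Gamma|z|\Lambda^{-3}\le\Gamma\rho\nu^2\Lambda^{-4}$, which proves the first bound in \eqref{upper}.

In the same way, $|m_3(z,r)-m_3(z,\rho)|\lesssim\Gamma\Lambda^{-3}$. Treating $|z|\le\rho$ and $|z|>\rho$ separately, we find $|m_3(z,\rho)+2\Lambda^{-2}|\lesssim|z|\Lambda^{-3}$. Since $|w/r-v/\rho|\lesssim\rho_*/\rho$, the second bound follows. Finally, \eqref{F1} and \eqref{F2} follow from \eqref{upper} and \eqref{elem}.
\end{proof}

The lower bound extends the classical ellipticity estimate for the Landau operator~\cite{DV} to all frequencies.

\begin{lemma}\label{Lem:Lower}
Let $G\ge0$, $\int G=1$ and $\int|v|^2G+\|G\|_{L^3}\le C_0$. Then $A_G=\int\hat K(z,w)G_*\dd v_*$ satisfies
\[
\re(\bar\xi\cdot A_G\xi)\ge c\Big(|\xi|_z^2+\frac{\rho^2\re z}{\Lambda^4}|\xi|^2\Big),\qquad\re z\ge0,
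\]
where $c>0$ depends only on $\phi$ and $C_0$.
\end{lemma}

\begin{proof}
By continuity, we may assume $\re z>0$. Since $\hat K$ is symmetric, it suffices to consider real unit vectors $\xi$. Formula \eqref{Kdef} and the inequality $\re(z-ip\cdot w)^{-1}>0$ show that $\re\hat K$ is non-negative and increases with $|\mathcal F\phi|^2$. By (P2), we may therefore assume $\phi=\phi_0$. In this case $\hat K=(z+r)^{-1}\Pi+z(z+r)^{-2}(I-\Pi)$, and
\[
\re\frac1{z+r}=\frac{r+\re z}{|z+r|^2},\qquad\re\frac{z}{(z+r)^2}=\frac{2r|z|^2+(r^2+|z|^2)\re z}{|z+r|^4}.
\]
As $r,|z|\le|z+r|$, we obtain
\begin{equation}\label{ReK}
2\,\xi\cdot(\re\hat K)\xi\ge\frac{r|\Pi\xi|^2}{|z+r|^2}+\frac{r|z|^2+r^2\re z}{|z+r|^4}.
\end{equation}
By the inequalities of Chebyshev and H\"older, there are $R,\delta>0$, depending only on $C_0$, such that the set $\{|v_*|\le R,\ \operatorname{dist}(v_*,v+\R\xi)\ge\delta\}$ carries at least half of the mass of $G$. On this set, $r$ is comparable to $\rho$ and $|\Pi\xi|\ge\delta/r$. By \eqref{geom}, it follows that $|\Pi\xi|\gtrsim|\xi^\perp|+\rho^{-1}$ there. We integrate \eqref{ReK} over this set and use $\rho^{-1}\Lambda^{-2}\ge\rho\Lambda^{-4}$.
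\end{proof}

For a function of time, we put $|u|_\eps=\|u\|_{L^\infty}+\eps^{1/2}\|u'\|_{L^2}$.

\begin{lemma}\label{Lem:Mult}
Fix $v$ and $\sigma>0$. For $\xi\in L^2(0,\infty;\C^3)$,
\[
\int_\R|\widehat{u\xi}(\zeta)|_z^2\dd\omega\le C|u|_\eps^2\int_\R|\hat\xi(\zeta)|_z^2\dd\omega ,
\]
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $m(\omega)$ be either $1/\Lambda$ or $\nu/\Lambda^2$. In both cases, the derivative of $\log m$ with respect to $|z|$ has modulus at most $1/(1+|z|)$. Hence
\[
\Big|\frac{m(\omega)}{m(\omega')}-1\Big|\le\frac{\eps|\omega-\omega'|}{1+\eps\min\{|\omega|,|\omega'|\}} .
\]
Extend $u$ by $u(0)$ and $\xi$ by zero to $t<0$. On the Fourier side, the operator $[m(D_t),u]\,m(D_t)^{-1}$ has a kernel bounded by $\eps|\mathcal F(u')(\omega-\omega')|/(1+\eps\min\{|\omega|,|\omega'|\})$. Its Hilbert--Schmidt norm is thus at most $C\eps^{1/2}\|u'\|_{L^2}$. Therefore $m(D_t)\,u\,m(D_t)^{-1}$ has norm at most $C|u|_\eps$ on $L^2(\R)$. We apply this to $m(D_t)(e^{-\sigma t}\xi^\perp)$ and $m(D_t)(e^{-\sigma t}\xi)$, respectively.
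\end{proof}

Equation \eqref{main} exchanges kinetic energy with the correlations. This exchange is described by the symmetric form
\[
\cU(h,F)(t)=\frac2\eps\int_0^t\!\iint\tau\big(3\kappa(\tau r)+\tau r\kappa'(\tau r)\big)\Big|_{\tau=\frac{t-s}\eps}(h_*F)(s)\dd v\dd v_*\dd s .
\]

\begin{lemma}\label{Lem:Cons}
For $f\in C([0,T];H^2_7)$, we have
\[
\int\cQ(f,f)\,(1,v,|v|^2)\dd v=\Big(0,\,0,\,\eps\frac{\textup d}{\textup dt}\cU(f,f)\Big).
\]
Moreover, for $1\le\Theta\le2$,
\begin{equation}\label{U}
\|\cU(h,F)\|_{L^2_t}\lesssim\|\rho^4h\|_{L^\infty_{t,v}}\|F\|_{L^2_tL^2_2},\qquad\big\|\cU(M_\Theta,M_\Theta)-\|\phi\|_{L^2}^2/\Theta\big\|_{L^2_t}\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
The kernel $K$ is even in $w$, while $Z(f)$ is odd under the exchange of $v$ and $v_*$. This gives the identities for mass and momentum, and allows us to replace $\nabla|v|^2=2v$ by $w$ in the one for energy. The latter then follows from $Kw=\partial_\tau(\tau\kappa(\tau r))w$ and
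\[
-\iint\tau\kappa(\tau r)\,w\cdot Z(f)=2\iint\operatorname{div}_w\big(\tau\kappa(\tau r)w\big)ff_* .
\]
The $L^1$ norm of the kernel of $\cU$ over $(\tau,\infty)$ is $O(r^{-2}(1+\tau r)^{-4})$, and Young's inequality gives the first bound in \eqref{U}. We also have
\[
\int_0^\infty\tau\big(3\kappa(\tau r)+\tau r\kappa'(\tau r)\big)\dd\tau=\frac1{r^2}\int_0^\infty x\kappa(x)\dd x=\frac{\|\phi\|_{L^2}^2}{r^2},\qquad\iint\frac{M_\Theta M_{\Theta*}}{r^2}=\frac1{2\Theta}.
\]
The difference in the second bound is therefore $O((1+t/\eps)^{-1})$.
\end{proof}

\subsection{The Landau flow}
We rely on two known results, both under assumption (D).
\begin{enumerate}
\item[(L1)] Problem \eqref{Landau} has a global non-negative solution $\bar f$, smooth in $t\ge0$ with values in the Schwartz class, and its Fisher information $4\int|\nabla\sqrt{\bar f}|^2$ is finite and non-increasing. This is the main result of~\cite{GS}. Smoothness up to $t=0$ comes from the local theory of~\cite{HST} and the uniqueness theorem of~\cite{Fournier}.
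\item[(L2)] For all $l,p>0$, we have $\int\rho^l\bar f\dd v\le C_l(1+t)$ and $\int\bar f\log(\bar f/M)\dd v\le C_p(1+t)^{-p}$; see~\cite{CDH}.
\end{enumerate}
We upgrade this convergence by the method of slowly growing bounds~\cite{TV}.

\begin{proposition}\label{Prop:Landau}
For all $n,l,p\ge0$, it holds that $\|\bar f(t)-M\|_{H^n_l}+\|\partial_t\bar f(t)\|_{H^n_l}\lesssim(1+t)^{-p}$.
\end{proposition}

\begin{proof}
By (L1) and the Sobolev inequality, $\bar f$ is bounded in $L^1\cap L^3$. Put $A=a*\bar f$ and $b=(\operatorname{div}a)*\bar f$. Lemma~\ref{Lem:Lower} gives $\rho^{-3}I\lesssim A\lesssim I$. We write $\partial_t\partial^\alpha\bar f=\nabla\cdot(A\nabla\partial^\alpha\bar f+J_\alpha)$ and test with $\rho^{2l}\partial^\alpha\bar f$ to obtain
\begin{equation}\label{LandauEnergy}
\frac{\textup d}{\textup dt}\|\bar f\|_{H^n_l}^2+c\|\bar f\|_{H^{n+1}_{l-3/2}}^2\lesssim\|\bar f\|_{H^n_l}^2+\sum_{|\alpha|\le n}\|J_\alpha\|_{L^2_{l+3/2}}^2 .
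\end{equation}
We claim that $\|\bar f(t)\|_{H^n_l}$ and $\int_0^t\|\bar f\|_{H^{n+1}_l}^2$ grow at most polynomially for every $l$. By (L2) and H\"older's inequality, $\|\rho^l\bar f\|_{L^2\cap L^{12/5}}$ grows at most polynomially. Convolution with $r^{-2}$ maps $L^{12/5}$ to $L^{12}$ and $L^2$ to $L^6$. Since $J_0=-b\bar f$, the claim holds for $n=0$.

Let $n\ge1$ and assume the claim for $n-1$. The flux $J_\alpha$ is a sum of terms $\partial^\beta A\,\nabla\partial^{\alpha-\beta}\bar f$ with $\beta\ne0$ and terms $\partial^\beta b\,\partial^{\alpha-\beta}\bar f$. The first factor is bounded in $L^6$ by $C\|\bar f\|_{H^{n-1}}$, except in $(\partial^\alpha b)\bar f$ with $|\alpha|=n$. There we use $\|\partial^\alpha b\|_{L^{12}}\lesssim\|\rho^{3/2}\partial^\alpha\bar f\|_{L^3}$ and put the second factor in $L^{12/5}$. Thus, for some $p$,
\[
\|J_\alpha\|_{L^2_{l+3/2}}^2\lesssim(1+t)^p\sum_{|\gamma|\le n}\|\rho^{l+3/2}\partial^\gamma\bar f\|_{L^3}^2\lesssim(1+t)^p\|\bar f\|_{H^n_{l+9/2}}\|\bar f\|_{H^{n+1}_{l-3/2}} .
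\]
Young's inequality and integration of \eqref{LandauEnergy} prove the claim for $n$.

By (L2) and the Csisz\'ar--Kullback inequality, $\|\bar f-M\|_{L^1}$ decays faster than any power of $t$. Interpolation with the polynomial bounds gives the estimate for $\bar f-M$. The estimate for $\partial_t\bar f=Q_0(\bar f,\bar f)-Q_0(M,M)$ follows.
\end{proof}

In particular, the family $\mathcal G=\{\bar f(t):t\ge0\}\cup\{M\}$ is bounded in the Schwartz class. All constants below are uniform in $G\in\mathcal G$.

\section{The functional setting and the linearization}\label{Sec:Setting}
Fix an integer $N\ge6$ and a number $k\ge11$, and write $(S,\Phi)_k=\int\rho^{2k}S\bar\Phi\dd v$. At a given frequency, the dissipation norm and its dual are
\[
\|F\|_V^2=\int\rho^{2k}\big(|\nabla F|_z^2+\rho^{-3}|F|^2\big)\dd v,\qquad\|S\|_{V'}=\sup_{\Phi\in C_c^\infty,\ \|\Phi\|_V\le1}|(S,\Phi)_k| .
\]
We set $\|F\|_{V_n}^2=\sum_{|\alpha|\le n}\|\partial^\alpha F\|_V^2$ and $\|S\|_{V'_n}^2=\sum_{|\alpha|\le n}\|\partial^\alpha S\|_{V'}^2$. These norms depend on $z$, and they are uniformly equivalent for $z$ in a bounded set. From \eqref{elem}, we have $\|\Phi\|_V\lesssim\|\Phi\|_{H^1_{k-1/2}}$, and so
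\begin{equation}\label{dual}
\|\rho^{k+1/2}S\|_{H^{-1}}\lesssim\|S\|_{V'}\le\|S\|_{L^2_{k+3/2}} .
\end{equation}
The inequality $\|u\|_{L^2}\lesssim\|u\|_{H^{-1}}+\|\nabla u\|_{H^{-1}}$ gives
\begin{equation}\label{negative}
\|S\|_{H^{N-1}_{k+1/2}}\lesssim\sum_{|\alpha|\le N}\|\rho^{k+1/2}\partial^\alpha S\|_{H^{-1}} .
\end{equation}
Since $\nabla\rho^{2k}=2k\rho^{2k-2}v$, the bound for $|v|_z$ in \eqref{elem} also shows that
\begin{equation}\label{flux}
\|\nabla\cdot J\|_{V'}\lesssim\|\gamma\|_{L^2_k}\qquad\text{if }\ |J(v)\cdot\xi|\le\gamma(v)|\xi|_z\ \text{ for all }\xi .
\end{equation}
The completed dissipation norm is
\[
\|F\|_W^2=\|F\|_{V_N}^2+\frac{|\zeta|}{1+\eps|\zeta|}\|F\|_{H^N_{k-3/2}}^2+|\zeta|^2\|F\|_{H^{N-1}_{k+1/2}}^2 .
\]
We let $X$ and $Y$ be the Banach spaces of real functions in $L^2((0,\infty)\times\R^3)$ with finite norms
\[
\|F\|_X^2=\sup_{\sigma>0}\int_\R\|\hat F(\zeta)\|_W^2\dd\omega,\qquad\|S\|_Y^2=\sup_{\sigma>0}\int_\R\|\hat S(\zeta)\|_{V'_N}^2\dd\omega .
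\]
By \eqref{dual} and \eqref{negative}, $L^2_tH^N_{k+3/2}\hookrightarrow Y\hookrightarrow L^2_tH^{N-1}_{k+1/2}$.

\begin{lemma}\label{Lem:X}
Every $F\in X$ is continuous with values in $H^{N-1}_{k-1/2}$, vanishes at $t=0$, and tends to zero in this space as $t\to\infty$. Moreover,
\begin{equation}\label{Xemb}
\|F\|_{L^2_tH^N_{k-3/2}}+\|\partial_tF\|_{L^2_tH^{N-1}_{k+1/2}}+\sum_{|\alpha|\le N-1}\big\|\sup_t|\partial^\alpha F|\big\|_{L^2_{k-1/2}}\lesssim\|F\|_X .
\end{equation}
For any time interval $I$ of length $\delta\le1$,
\begin{equation}\label{short}
\|\one_IF\|_{L^2_tH^N_{k-3/2}}\lesssim(\delta^{1/4}+\eps^{1/2})\|F\|_X .
\end{equation}
\end{lemma}

\begin{proof}
The Paley--Wiener theorem gives $F(0)=0$ and bounds the first two terms in \eqref{Xemb}. The third term, the continuity and the decay follow from
\[
\rho^{2k-1}|\partial^\alpha F(t,v)|^2\le2\int_t^\infty\rho^{k-3/2}|\partial^\alpha F|\;\rho^{k+1/2}|\partial_t\partial^\alpha F|\dd s .
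\]
For \eqref{short}, split $e^{-\sigma t}F$ at the frequency $|\omega|=\delta^{-1/2}$. The low frequencies contribute $\delta^{1/4}$ by Bernstein's inequality. For the high ones, we use $|\zeta|/(1+\eps|\zeta|)\ge\frac12\min\{\delta^{-1/2},\eps^{-1}\}$. We then let $\sigma\to0$.
\end{proof}

Our plan is to solve \eqref{main} by a fixed-point argument in $X$ around the Landau solution. The relevant linear operator is
\begin{equation}\label{cP}
\cP F=\partial_tF-\cQ(\bar f,F)-\cQ(F,\bar f)+PF .
\end{equation}
The term $PF$ removes the neutral modes, and the conservation laws will allow us to discard it at the end. We call a linear operator \emph{causal} if, for every $t_0$, it preserves the property of vanishing on $(0,t_0)$.

\section{Energy estimates}\label{Sec:Energy}
We first estimate the linear terms, with coefficients frozen in time, and then the nonlinear ones. Let $\re\zeta>0$. For $G\in\mathcal G$, put $L_GF=\zeta F-Q_z(G,F)$. The computations take place in the space $\cH_0$ with norm
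\[
\|F\|_{\cH_0}^2=\int\rho^{2k}\big(|F|^2+\rho^{-1}|(\nabla F)^\perp|^2+\rho^{-2}|\nabla F|^2\big)\dd v ,
\]
in which $C_c^\infty$ is dense. We write $F\in\cH_n$ if $\partial^\alpha F\in\cH_0$ for $|\alpha|\le n$. By Lemma~\ref{Lem:Upper}, $(L_GF,\Phi)_k$ is a bounded form on $\cH_0$ for fixed $\zeta$ and $\eps$, and it is holomorphic in $\zeta$.

For $\beta\ne0$, the function $\partial^\beta G$ is mass-free, so $m_0I$ and $b_0$ can be subtracted from the kernels in $Q_z(\partial^\beta G,\cdot)$. Hence \eqref{Leibniz}, \eqref{F1} and \eqref{flux} yield the commutator estimate
\begin{equation}\label{comm}
\|[\partial^\alpha,L_G]F\|_{V'}\lesssim\|F\|_{V_{|\alpha|-1}},\qquad|\alpha|\ge1 .
\end{equation}
The same bound holds for $[\partial^\alpha,\rho^{-3}]$. Likewise, \eqref{F2}, \eqref{Gamma} and \eqref{flux} give
\begin{equation}\label{nonlocal}
\|Q_z(F,M)\|_{V'_n}+\|PF\|_{V'_n}\lesssim\|F\|_{H^n_7}.
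\end{equation}

\begin{proposition}\label{Prop:Energy}
There are $c_1,C_1>0$, independent of $k$, such that for $F\in\cH_0$
\begin{equation}\label{E1}
\begin{aligned}
\re(L_GF,F)_k\ge{}&\re\zeta\,\|F\|_{L^2_k}^2+c_1\int\rho^{2k}\Big(|\nabla F|_z^2+\frac{\rho^2\re z}{\Lambda^4}|\nabla F|^2\Big)\dd v\\
&+\int\rho^{2k-3}\Big(\frac{2k|v|^2}{\Lambda^2}-C_1-C_1k^2\theta^2\Big)|F|^2\dd v .
\end{aligned}
\end{equation}
For $G=M$, they depend only on $\phi$. Furthermore, for $F\in\cH_N$,
\begin{equation}\label{E2}
\|F\|_W\lesssim\|F\|_{V_N}+\|L_GF\|_{V'_N}.
\end{equation}
\end{proposition}

\begin{proof}
With $b_G=\int\hat BG_*\dd v_*$, we have
\[
(L_GF,F)_k=\zeta\|F\|_{L^2_k}^2+\int\rho^{2k}(A_G\nabla F-b_GF)\cdot\big(\nabla\bar F+2k\rho^{-2}v\bar F\big)\dd v .
\]
Lemma~\ref{Lem:Lower} handles the term with two gradients. Since $\int G=1$, Lemma~\ref{Lem:Upper} and \eqref{elem} give, with constants independent of $k$,
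\begin{align*}
\rho^{-2}|v\cdot A_G\nabla F|&\lesssim\rho^{-1}|m_0||\nabla F|+\rho^{-2}|v|_z|\nabla F|_z\lesssim\theta\rho^{-3/2}|\nabla F|_z,\\
|(b_G-b_0)\cdot\nabla\bar F|&\lesssim\rho^{-3/2}|\nabla F|_z,\qquad\rho^{-1}|b_G-b_0|\lesssim\theta\rho^{-3}.
\end{align*}
The field $b_0$ is real, so an integration by parts yields
\[
-\re\int b_0F\cdot\nabla(\rho^{2k}\bar F)\dd v=\int\rho^{2k}\Big(\frac12\operatorname{div}b_0+\frac{2k|v|^2}{\rho^3\Lambda^2}\Big)|F|^2\dd v .
\]
As $|\operatorname{div}b_0|\lesssim\rho^{-3}$, Young's inequality proves \eqref{E1}.

To obtain the second term of the $W$-norm, we test with $\rho^{-3}F$, noting that $\|\rho^{-3}F\|_V\lesssim\|F\|_V$. By \eqref{F1}, \eqref{flux} and \eqref{elem},
\begin{equation}\label{split}
\begin{gathered}
Q_z(G,F)=\nabla\cdot(m_0\nabla F-b_0F)+S_1,\\
\|S_1\|_{V'}+\|m_0\nabla F-b_0F\|_{L^2_{k+1/2}}\lesssim\|F\|_V .
\end{gathered}
\end{equation}
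Moreover, $\Lambda\le\rho\nu$ implies $\rho^{-3}|m_0||\nabla F|^2\lesssim|z||\nabla F|_z^2$, and we have $\rho^{-3}|b_0||\nabla F|\lesssim\rho^{-7/2}|\nabla F|_z$. It follows that
\[
|\zeta|\|F\|_{L^2_{k-3/2}}^2\lesssim(1+|z|)\|F\|_V^2+\|L_GF\|_{V'}^2 .
\]
We divide by $1+|z|$, apply the result to $\partial^\alpha F$, and use \eqref{comm}.

Finally, \eqref{split}, \eqref{comm} and \eqref{dual} bound $|\zeta|\|\rho^{k+1/2}\partial^\alpha F\|_{H^{-1}}$ by the right-hand side of \eqref{E2} for $|\alpha|\le N$. By \eqref{negative}, this controls the third term of the $W$-norm.
\end{proof}

We now fix $k_0=\max\{11,\frac83(5C_1+1)\}$, with the constant $C_1$ belonging to $G=M$, and assume $k\ge k_0$. With the constant $C_1$ valid for all of $\mathcal G$, we put $\lambda=C_1(1+k^2)+1$.

\begin{theorem}\label{Thm:Resolvent}
There is $\eps_1>0$ such that the following holds for $\eps\le\eps_1$ and $\re\zeta>0$. Let $L$ be one of the operators
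\[
L_G+\lambda\rho^{-3}\quad(G\in\mathcal G),\qquad\qquad L_\infty=L_M-Q_z(\cdot,M)+P .
\]
Then $L:\cH_0\to\cH_0'$ is an isomorphism, where the dual is taken with respect to $(\cdot,\cdot)_k$. If $LF\in V'_N$, then $F\in\cH_N$ and
\begin{equation}\label{resolvent}
\|F\|_W\lesssim\|LF\|_{V'_N}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: the frozen operators.} Let $L=L_G+\lambda\rho^{-3}$. By \eqref{E1}, its form is coercive on $\cH_0$, so the Lax--Milgram theorem applies. We also have $\|F\|_V\lesssim\|LF\|_{V'}$ uniformly. Taking difference quotients shows that $LF\in V'_n$ implies $F\in\cH_n$. Induction on the number of derivatives, based on \eqref{comm}, gives $\|F\|_{V_N}\lesssim\|LF\|_{V'_N}$. Then \eqref{resolvent} follows from \eqref{E2}.

\emph{Step 2: the operator $L_\infty$ at high frequencies.} By \eqref{nonlocal} and \eqref{dual}, the difference of $L_\infty$ and $L_M+\lambda\rho^{-3}$ is uniformly bounded from $H^n_{k-3/2}$ to $V'_n$. The embedding $\cH_0\subset L^2_{k-3/2}$ is compact, and $\cH_{n-1}\subset H^n_{k-3/2}$. Hence $L_\infty$ is Fredholm of index zero, and $L_\infty F\in V'_N$ implies $F\in\cH_N$. It is thus enough to prove \eqref{resolvent} as an a priori estimate. Step 1 gives
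\[
\|F\|_W\lesssim\|L_\infty F\|_{V'_N}+\|F\|_{H^N_{k-3/2}} .
\]
There is a constant $R$ such that the second term of the $W$-norm absorbs the last term when $|\zeta|\ge R$ and $\eps\le1/R$.

\emph{Step 3: bounded frequencies.} Let $|\zeta|\le R$ and $\eps\le1/(kR)$. For $\rho\ge k$, we have $k\theta\le2$ and $2k|v|^2/\Lambda^2\ge3k/8$. By the choice of $k_0$, the last bracket in \eqref{E1} is then at least one. With \eqref{comm} and \eqref{nonlocal}, we obtain
\begin{equation}\label{compact}
\|F\|_{V_N}\lesssim\|L_\infty F\|_{V'_N}+\|F\|_{H^N_7}.
\end{equation}
In view of \eqref{E2}, it remains to remove the last term for small $\eps$.

Suppose this is impossible. Then there are $\eps_j\to0$, $\zeta_j\to\zeta$ and $F_j$ with $\|F_j\|_{V_N}=1$ and $\|L_\infty F_j\|_{V'_N}\to0$. The sequence $F_j$ is bounded in $H^{N+1}_{k-3/2}$, which embeds compactly into $H^N_7$. By \eqref{compact}, a subsequence has a weak limit $F\ne0$. Since $z_j\to0$,
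\[
\zeta F-Q_0(M,F)-Q_0(F,M)+PF=0,\qquad\re\zeta\ge0 .
\]
Integration against $1$, $v$ and $|v|^2$ gives $(\zeta+1)PF=0$, so $PF=0$.

We next show by Agmon's method that $F$ has Gaussian decay. With $A=a*M$, we have
\[
Q_0(M,F)=\nabla\cdot\big(A(\nabla F+vF)\big),\qquad Q_0(F,M)=(a*F):\nabla^2M+8\pi FM=O(\rho^2M).
\]
Furthermore, $\operatorname{div}(Av)=8\pi M$ and $Av=\ell(|v|)v$, where $\ell\gtrsim\rho^{-3}$. For $j\ge2$, define $\psi=\psi(|v|)$ by $\psi(0)=0$, $\psi'(x)=3x/4$ for $x\le j$, and $\psi'(x)=1/x$ for $x>j$. Then $e^\psi$ grows linearly, and we may test with $e^{2\psi}\bar F$. For $u=e^\psi F$, this gives
\[
\int\nabla\bar u\cdot A\nabla u+\int\big(\ell\psi'(|v|-\psi')-4\pi M\big)|u|^2\lesssim\int\rho^2Me^{3|v|^2/8}|u| .
\]
Since $\psi'(|v|-\psi')\ge3/4$ for $|v|\ge2$, the bracket exceeds $c\rho^{-3}$ outside a ball independent of $j$. Thus $u$ is bounded in $H^1_{-3/2}$ uniformly in $j$, and $e^{3|v|^2/8}F\in H^1_{-3/2}$.

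We can therefore test with $\bar\varphi$, where $\varphi=F/M$, and find
\[
\re\zeta\int M|\varphi|^2+\frac12\iint\frac{MM_*}{r}\big|\Pi\big(\nabla\varphi-(\nabla\varphi)_*\big)\big|^2=0 .
\]
The second integral vanishes only for $\varphi\in\operatorname{span}\{1,v_i,|v|^2\}$; see~\cite{DL,Guo}. Hence $F=PF=0$, a contradiction.
\end{proof}

We now turn to the nonlinear terms and to coefficients that depend on time. Define
\[
[h]_n=\sum_{|\beta|\le n}\sup_v\rho^9|\partial^\beta h(\cdot,v)|_\eps,\qquad\{g\}=\sum_{|\beta|\le N+1}\sup_{t,v}\rho^{k+2}|\partial^\beta g| .
\]

\begin{theorem}\label{Thm:Bilinear}
The following estimates hold:
\begin{align}
\|\cQ(h,F)\|_Y&\lesssim[h]_N\|F\|_X&&\text{if $h$ is mass-free},\label{B1}\\
\|\cQ(h,g)\|_Y&\lesssim\|h\|_{L^2_tH^N_7}\{g\},\label{B2}\\
\|\cQ(h,F)\|_Y&\lesssim\|h\|_X\|F\|_X&&\text{if $h$ is mass-free}.\label{B3}
\end{align}
\end{theorem}

\begin{proof}
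Fix $\sigma>0$ and write $\|S\|_\sigma^2=\int\|\hat S\|_{V'}^2\dd\omega$. Mollification in $v$ is uniformly bounded on $X$, so we may assume that $F$ is smooth in $v$. The transform of $\cQ(h,F)$ is $\nabla\cdot J$, where
\[
J=\int\big(\hat K\,\widehat{h_*\nabla F}-\hat B\,\widehat{h_*F}\big)\dd v_* .
\]
If $h$ is mass-free, we can replace the kernels by $\hat K-m_0I$ and $\hat B-b_0$. By \eqref{F1}, we may then use \eqref{flux} with
\[
\gamma=C\int\Gamma\big(|\widehat{h_*\nabla F}|_z+\rho^{-3/2}|\widehat{h_*F}|\big)\dd v_* .
\]
We take the $L^2_\omega$ norm and apply Minkowski's inequality, Lemma~\ref{Lem:Mult} and \eqref{Gamma}. The result is
\begin{equation}\label{B1zero}
\|\cQ(h,F)\|_\sigma\lesssim[h]_0\Big(\int\|\hat F\|_V^2\dd\omega\Big)^{1/2}.
\end{equation}
For arbitrary $h$, we use \eqref{F2}, Plancherel's theorem, and the second bound in \eqref{Gamma}, applied to $\|h(\cdot,v_*)\|_{L^2_t}$. This gives
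\begin{equation}\label{B2zero}
\|\cQ(h,g)\|_\sigma\lesssim\|h\|_{L^2_tL^2_7}\Big\|\rho^{k-1/2}\sup_t\big(|g|+|\nabla g|\big)\Big\|_{L^2\cap L^\infty}.
\end{equation}
Estimates \eqref{B1} and \eqref{B2} now follow from \eqref{Leibniz}.

For \eqref{B3}, consider $\cQ(\partial^\beta h,\partial^{\alpha-\beta}F)$ with $|\alpha|\le N$. If $|\beta|\le N-3$, the Sobolev embedding and \eqref{Xemb} give $[\partial^\beta h]_0\lesssim\|h\|_{H^1_tH^{N-1}_9}\lesssim\|h\|_X$, and we use \eqref{B1zero}. Otherwise $|\alpha-\beta|\le2$, and we use \eqref{B2zero} with $g=\partial^{\alpha-\beta}F$. Since $N-1\ge5$, the last factor there is at most $C\|F\|_X$ by \eqref{Xemb}.
\end{proof}

\section{Solvability of the linearized problem}\label{Sec:Linear}
The operators of Theorem~\ref{Thm:Resolvent} are the Laplace transforms of
\[
\cL_GF=\partial_tF-\cQ(G,F)+\lambda\rho^{-3}F,\qquad\cL_\infty F=\partial_tF-\cQ(M,F)-\cQ(F,M)+PF .
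\]

\begin{lemma}\label{Lem:Causal}
There is $\delta_0>0$ with the following property. Let $\eps\le\eps_1$, let $\cL$ be $\cL_G$ or $\cL_\infty$, and let $\mathcal T:X\to Y$ be causal with norm at most $\delta_0$. Then $\cL-\mathcal T$ has a causal right inverse $Y\to X$ whose norm is uniformly bounded. It provides the only solution $F\in X$ with $\hat F(\zeta)\in\cH_0$ for $\re\zeta>0$.
\end{lemma}

\begin{proof}
By a Neumann series, it suffices to treat $\mathcal T=0$. Given $S\in Y$, the function $L^{-1}\hat S(\zeta)$ is holomorphic. By \eqref{resolvent} and the Paley--Wiener theorem, it is the transform of some $F\in X$ with $\|F\|_X\lesssim\|S\|_Y$. Uniqueness follows from the injectivity of $L$.

For $\re\zeta\ge\sigma_0$ large enough, \eqref{E1} and \eqref{nonlocal} give $\|\hat F\|_{L^2_k}\le\|\hat S\|_{L^2_k}$. If $S$ vanishes on $(0,t_0)$, then $e^{\zeta t_0}\hat S$ belongs to the $L^2_k$-valued Hardy space of this half-plane. So does $e^{\zeta t_0}\hat F$, and therefore $F$ vanishes on $(0,t_0)$.
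\end{proof}

The Landau solution need not be close to any fixed function. We therefore freeze it on finitely many intervals and use causality to pass the error from one interval to the next.

\begin{theorem}\label{Thm:Linear}
For all sufficiently small $\eps$, the operator $\cP$ in \eqref{cP} has a linear right inverse $\cR:Y\to X$ whose norm is bounded independently of $\eps$. If $S$ is mass-free, then so is $\cR S$.
\end{theorem}

\begin{proof}
Let $t_j=j\delta$ and $I_j=(t_j,t_{j+1})$, where $\delta\in(0,1]$ and the final index $J$ are to be chosen. For $0\le j<J$, let $h_j=\bar f-\bar f(t_j)$ on $I_j$, extended continuously by constants in time. Let $h_J(t)=\bar f(\max\{t,t_J\})-M$. All these functions are mass-free. Define
\begin{align*}
\cP_jF&=\cL_{\bar f(t_j)}F-\cQ(h_j,F)-\cQ(\one_{I_j}F,\bar f)-\one_{I_j}(\lambda\rho^{-3}F-PF),\qquad j<J,\\
\cP_JF&=\cL_\infty F-\cQ(h_J,F)-\cQ(F,h_J).
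\end{align*}
Proposition~\ref{Prop:Landau} gives $[h_j]_N\lesssim\delta^{1/2}$ for $j<J$. By \eqref{B1}, \eqref{B2} and \eqref{short}, the causal operator $\cL_{\bar f(t_j)}-\cP_j:X\to Y$ has norm $O(\delta^{1/4}+\eps^{1/2})$. We fix $\delta$ so that this norm is at most $\delta_0$ for small $\eps$. The norm of $\cL_\infty-\cP_J$ is $O([h_J]_N+\{h_J\})$, and we fix $J$ so large that it is at most $\delta_0$ as well. By Lemma~\ref{Lem:Causal}, each $\cP_j$ has a causal, uniformly bounded right inverse $\cR_j$.

Theorem~\ref{Thm:Bilinear} shows that each difference $\cP_j-\cP:X\to Y$ is uniformly bounded. Suppose that $F$ vanishes on $(0,t_j)$. Then $(\cP_j-\cP)F$ vanishes on $(0,t_{j+1})$ if $j<J$, and vanishes identically if $j=J$. Starting from $S_0=S$, we set
\[
F_j=\cR_jS_j,\qquad S_{j+1}=S_j-\cP F_j=(\cP_j-\cP)F_j .
\]
By induction, $S_j$ vanishes on $(0,t_j)$ for $j\le J$, and $S_{J+1}=0$. Hence $\cR S=F_0+\dots+F_J$ is the required right inverse. Its mass $y(t)$ satisfies $y'+y=\int S\dd v$ and $y(0)=0$, which proves the last assertion.
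\end{proof}

\section{Global solvability and the Landau limit}\label{Sec:Global}
We can now prove the main result.

\begin{theorem}\label{Thm:Main}
Assume \textup{(P1)--(P3)} and \textup{(D)}, and let $\bar f$ be the solution of \eqref{Landau}. Let $n\ge9$ be an integer and $l\ge k_0+2$, where $k_0$ depends only on $\phi$. Then there are $\eps_0>0$ and $C>0$ such that, for $0<\eps\le\eps_0$, problem \eqref{main} has a unique solution $f_\eps\in C([0,\infty);H^n_l)$. It satisfies
\begin{equation}\label{rate}
C^{-1}\eps\le\sup_{t\ge0}\|f_\eps(t)-\bar f(t)\|_{H^n_l}\le C\eps .
\end{equation}
Moreover, $f_\eps(t)\to M_{\Theta}$ in $H^n_l$ as $t\to\infty$, where
\[
\Theta=\frac12\Big(1+\sqrt{1+\tfrac43\eps\|\phi\|_{L^2}^2}\Big).
\]
\end{theorem}

\begin{proof}
We take $N=n+1$ and $k=l+1$.

\emph{Step 1: a modified equation.} Let $\chi=\frac16(|v|^2-3)M$, so that $\int\chi\,(1,v,|v|^2)\dd v=(0,0,1)$. It suffices to solve
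\begin{equation}\label{modified}
\partial_tf=\cQ(f,f)-P(f-f_0)+\eps\,\cU(f,f)\chi,\qquad f(0)=f_0 .
\end{equation}
Indeed, by Lemma~\ref{Lem:Cons}, the function $y=P(f-f_0)-\eps\,\cU(f,f)\chi$ then satisfies $\partial_ty=-y$ and $y(0)=0$. Thus $y=0$, and $f$ solves \eqref{main}.

\emph{Step 2: an approximate solution.} In this step, all bounds hold with values in every weighted Sobolev space in $v$. Let $K_1(\tau,w)=\int_\tau^\infty K(\tau',w)\dd\tau'$. For any $Z=Z(t)$, an integration by parts gives
\begin{equation}\label{parts}
\frac1\eps\int_0^tK\Big(\frac{t-s}\eps\Big)Z(s)\dd s=aZ(t)-K_1\Big(\frac t\eps\Big)Z(0)-\int_0^tK_1\Big(\frac{t-s}\eps\Big)Z'(s)\dd s .
\end{equation}
Since $|K_1|\lesssim r^{-1}(1+\tau r)^{-4}$, we have $\int|K_1|\rho_*^{-4}\dd v_*\lesssim(1+\tau)^{-2}$. Derivatives in $v$ at fixed $w$ fall on $Z$ only. By Proposition~\ref{Prop:Landau}, the error $E=\cQ(\bar f,\bar f)-\partial_t\bar f$ therefore satisfies
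\[
\|E\|_{L^1_t}\lesssim\eps,\qquad\|E\|_{L^2_t}\lesssim\eps^{1/2}.
\]
Put $\mu=M_\Theta-M=O(\eps)$. The choice of $\Theta$ means that
\[
P\mu=3(\Theta-1)\chi=\eps\|\phi\|_{L^2}^2\Theta^{-1}\chi .
\]
Define the corrector $q$ by $\partial_tq+q=E+\mu$ and $q(0)=0$. It is mass-free, and $q-\mu=-e^{-t}\mu+\int_0^te^{s-t}E(s)\dd s$. Hence $q(t)\to\mu$ as $t\to\infty$, and
\begin{equation}\label{q}
\|q-\mu\|_{L^2_t\cap L^\infty_t}+\eps^{1/2}\|\partial_tq\|_{L^2_t}\lesssim\eps,\qquad[q]_N+\{q\}\lesssim\eps .
\end{equation}
Let $g=\bar f+q$. As $P(\bar f-f_0)=0$, the right-hand side of \eqref{modified} evaluated at $g$ exceeds $\partial_tg$ by
\[
S=\big(\cQ(g,g)-\cQ(\bar f,\bar f)\big)+(I-P)(q-\mu)+\eps\big(\cU(g,g)-\|\phi\|_{L^2}^2/\Theta\big)\chi .
\]
We claim that $\|S\|_{L^2_t}\lesssim\eps$. For the second term, this is \eqref{q}. For the third, it follows from \eqref{U}, since $g-M_\Theta$ is bounded in $L^2_t$. For the first term, we write
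\[
Z(g)-Z(\bar f)=\big(Z(M_\Theta)-Z(M)\big)+Z_1 .
\]
Every product in $Z_1$ contains either $q-\mu$, or both $\mu$ and $\bar f-M$. Thus $Z_1=O(\eps)$ in $L^2_t$, and so is its contribution, because $\|K\|_{L^1_\tau}\lesssim1/r$. The bracket is $O(\eps)$, independent of time, and parallel to $w$. Since $aw=0$, identity \eqref{parts} bounds its contribution by $C\eps(1+t/\eps)^{-2}$. This proves the claim. In particular, $\|S\|_Y\lesssim\eps$, and $S$ is mass-free.

\emph{Step 3: the fixed point.} The function $f=g+F$ solves \eqref{modified} if $F=\cR\mathcal N(F)$, where
\[
\mathcal N(F)=S+\cQ(q,F)+\cQ(F,q)+\cQ(F,F)+\eps\,\cU(2g+F,F)\chi .
\]
The function $\mathcal N(F)$ is mass-free, so $\cR\mathcal N$ acts on the closed subspace of mass-free elements of $X$. For such $F$ and $\tilde F$, Theorem~\ref{Thm:Bilinear}, \eqref{U} and \eqref{q} give
\begin{align*}
\|\mathcal N(F)\|_Y&\lesssim\eps+\eps\|F\|_X+\|F\|_X^2,\\
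\|\mathcal N(F)-\mathcal N(\tilde F)\|_Y&\lesssim\big(\eps+\|F\|_X+\|\tilde F\|_X\big)\|F-\tilde F\|_X .
\end{align*}
By Theorem~\ref{Thm:Linear}, the map $\cR\mathcal N$ is a contraction of a ball of radius $C\eps$ when $C$ is large and $\eps$ is small. Let $F$ be its fixed point and $f_\eps=\bar f+q+F$.

Lemma~\ref{Lem:X} and \eqref{q} yield the upper bound in \eqref{rate} and the convergence to $M+\mu=M_\Theta$. The lower bound follows by letting $t\to\infty$, because $\|M_\Theta-M\|_{L^2}\gtrsim\Theta-1\gtrsim\eps$.

\emph{Step 4: uniqueness.} Let $\tilde f\in C([0,T];H^n_l)$ be another solution that agrees with $f_\eps$ up to some time $t_0<T$. We now use the spaces $X$ and $Y$ with indices $N=6$ and $k=k_0$. Let $F$ be $\tilde f-f_\eps$ multiplied by a smooth cut-off in time that equals one near $t_0$ and vanishes near $T$. By the equation, $F\in L^2_tH^9_{k_0+2}\cap H^1_tH^7_{k_0+2}$. Hence $F\in X$, $\hat F(\zeta)\in\cH_0$, and $\cL_{\bar f(t_0)}F\in Y$.

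Let $I=(t_0,t_0+\delta)$. Put $h=f_\eps-\bar f(t_0)$ and $\tilde g=\tilde f$ on $I$, and extend both continuously by constants in time. Define
\[
\mathcal TF=\cQ(h,F)+\cQ(\one_IF,\tilde g)+\one_I\lambda\rho^{-3}F .
\]
For small $\delta$, the function $(\cL_{\bar f(t_0)}-\mathcal T)F$ vanishes on $(0,t_0+\delta)$. Steps 2 and 3 show that $h$ is mass-free with $[h]_6\lesssim\eps+\delta^{1/2}$. By continuity, $\{\tilde g\}\lesssim1$ for small $\delta$, with a constant independent of $\tilde f$. Thus the norm of $\mathcal T$ is $O(\delta^{1/4}+\eps^{1/2})$. After reducing $\eps_0$, Lemma~\ref{Lem:Causal} implies that $F=0$ on $(0,t_0+\delta)$. The two solutions therefore agree on $[0,T]$.
\end{proof}

Thus, for every datum satisfying (D), however far from equilibrium, the truncated hierarchy \eqref{BBGKY} stays within $O(\eps)$ of the Landau flow for all times once $\eps$ is small enough. It relaxes to a Maxwellian of temperature $1+\frac13\eps\|\phi\|_{L^2}^2+O(\eps^2)$. The excess over the Landau temperature is the energy released as the correlations form, and it is the reason why the rate in \eqref{rate} cannot be improved.

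\end{document}
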